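\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\M}{\mathrm M}
\allowdisplaybreaks

\begin{document}

\title{Rigidity of holomorphic mappings between balls below the H\"older exponent one half}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a nonconstant CR map from a connected open piece of the unit sphere of $\C^n$ to the unit sphere of $\C^N$, $N\leq 2n-2$, is linear fractional as soon as it is H\"older continuous with a certain exponent smaller than $1/2$. This was previously known for maps of class $C^2$. The statement fails for small exponents, already when $N=n+1$, so the critical exponent lies strictly between $0$ and $1/2$. Our method is a maximum principle inside the ball. It also shows that for $N\leq 2n-1$ every holomorphic quasi-isometric embedding of $\B^n$ into $\B^N$ is totally geodesic, and it removes the lattice from a theorem of Cao and Mok.
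\end{abstract}

\section{Introduction}

The linearity theorem is the prototype of the rigidity theorems in CR geometry of positive codimension. It says that for $N\leq 2n-2$, a proper holomorphic map $f:\B^n\to\B^N$ between unit balls which is regular enough at the boundary is \textit{standard}, that is, of the form $z\mapsto\psi(z,0)$ with $\psi\in\mathrm{Aut}(\B^N)$. Webster~\cite{We} proved this for $C^3$ maps and $N=n+1$. Faran~\cite{Fa} treated the full range for maps holomorphic across the boundary. The regularity was lowered to $C^{N-n+1}$ by Forstneri\v c~\cite{Fo2}, and to $C^2$ by Huang~\cite{Hu} in 1999, after Cima--Suffridge~\cite{CS} had reached $C^2$ in codimension one. In the other direction, Dor~\cite{Do} and Hakim~\cite{Ha} found non-standard proper maps $\B^n\to\B^{n+1}$ continuous up to the boundary. It has remained a basic problem to find where rigidity begins between $C^0$ and $C^2$. To our knowledge, even the case of $C^1$ maps from $\B^3$ to $\B^4$ has been open. For H\"older exponents greater than $1/2$, rigidity was recently obtained in~\cite{HZ}, in any codimension, for maps having a Zariski dense group of symmetries.

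The known proofs of the linearity theorem start from the identity $|f|^2=1$ on the sphere. One either differentiates it, or polarizes it as in the theory of local orthogonal maps of Gao--Ng~\cite{GN}. The polarization depends on the real analyticity, across the sphere, of the quotient
$$Q_f=\frac{1-|f|^2}{1-|z|^2}.$$
We study this quotient inside the ball, where it is always real analytic. It turns out that slow growth of $Q_f$ near one boundary point already forces $f$ to be standard, and no boundary values are needed.

We equip the balls with their complex hyperbolic metrics $\omega$, normalized so that the standard maps are isometric. The following well-known family shows which dimensions can be expected.

\medskip
\noindent\textbf{Example.} \textit{D'Angelo's map $f_\theta(z)=(z_1,\ldots,z_{n-1},z_n\cos\theta,z_nz\sin\theta)$ from $\B^n$ to $\B^{2n}$ satisfies
$$1-\la f_\theta(z),f_\theta(w)\ra=(1-\la z,w\ra)(1+z_n\bar w_n\sin^2\theta).$$
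For $0<\theta<\pi/2$ it is not standard, although $f_\theta^*\omega\geq(\cos^2\theta)\,\omega$ and distances change by a bounded amount. For $\theta=\pi/2$ it reduces to the Whitney map, a non-standard proper polynomial map into $\B^{2n-1}$.}
\medskip

Our rigidity results are collected in the next theorem. By the example, all four bounds on $N$ are sharp.

\begin{theorem}\label{intro1}
For every $n\geq 2$ there is $\delta=\delta(n)\in(0,1)$ with the following property. Let $N\geq n$, let $U\subset\C^n$ be a Euclidean ball centered at a point of $\partial\B^n$, and let $f:U\cap\B^n\to\B^N$ be holomorphic. Then $f$ is standard in each of the following cases:
\begin{itemize}
\item[$(i)$] $N\leq 2n-2$ and $1-|f(z)|\leq C(1-|z|)^{1-\delta}$ for some $C$; \hfill{\rm(Theorem~\ref{growth})}
\item[$(ii)$] $N\leq 2n-2$ and $f$ extends continuously to $U\cap\overline{\B^n}$, with boundary values which lie in $\partial\B^N$ and are H\"older continuous of exponent $\frac12-\frac\delta2$. \hfill{\rm(Theorem~\ref{holder})}
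\end{itemize}
A holomorphic map $f:\B^n\to\B^N$ is also standard in each of the following cases:
\begin{itemize}
\item[$(iii)$] $N\leq 2n-1$ and $f^*\omega\geq c\,\omega$ for some $c>0$; \hfill{\rm(Theorem~\ref{immersion})}
\item[$(iv)$] $N\leq 2n-1$ and $f$ is a quasi-isometric embedding. \hfill{\rm(Theorem~\ref{coarse})}
\end{itemize}
\end{theorem}

The exponent in $(ii)$ cannot be replaced by an arbitrary positive number:

\begin{theorem}\label{intro2}
For every $n\geq2$ there is a non-standard proper holomorphic map $\B^n\to\B^{n+1}$ which is continuous on $\overline{\B^n}$ and has H\"older continuous boundary values.
\end{theorem}

Thus, for $n<N\leq 2n-2$, the infimum of the H\"older exponents for which the linearity theorem holds belongs to the open interval $(0,\frac12)$. We do not determine its value, and our $\delta$ is not effective. Part $(ii)$ contains the linearity theorems quoted above and settles the $C^1$ and Lipschitz cases. Part $(iii)$ contains the theorem of Cao--Mok~\cite{CM} on immersions between compact ball quotients. These relations are discussed in Section~\ref{proper}.

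We close with an outline of the method. The Levi form of $\log Q_f$ is the defect $\omega-f^*\omega$, a form which was used in~\cite{CM} and~\cite{YZ}. Let $\lambda_f$ be its norm. By a rescaling in the spirit of Pinchuk's scaling method, we reduce $(i)$ to showing that a weighted version of $Q_f\lambda_f$ cannot attain a maximum. For this we look at the points where $df$ takes some vector to a prescribed vector of $\C^N$. In low codimension these points form analytic sets of positive dimension. The set passing through a maximum point has to lie in a linear subspace on which $f$ is isometric. Maximality also forces the neighboring sets to stay close to that subspace in the hyperbolic metric. In Euclidean terms their displacement then tends to zero at the boundary, and this contradicts the maximum principle (Proposition~\ref{family}).

\section{Definitions and basic properties}

Throughout, $N\geq n\geq2$. We regard $\C^n$ as the subspace $\C^n\times\{0\}$ of $\C^N$ and put $v=(1,0,\ldots,0)$. On any unit ball we write $\rho(z)=1-|z|^2$ and
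$$
P_z(\tau)=|\tau|^2+\frac{|\la\tau,z\ra|^2}{\rho(z)},\qquad
\|\tau\|_z^2=\frac{P_z(\tau)}{\rho(z)}=-\partial_\tau\bar\partial_\tau\log\rho(z).
$$
The latter is the metric $\omega$. We refer to~\cite{Ru} for the geometry of the ball and to~\cite{Ch} for standard facts on analytic sets.

\begin{definition}
Let $\Omega\subset\B^n$ be open and $f:\Omega\to\B^N$ be holomorphic. The \textbf{multiplier} of $f$ is $Q_f=(\rho\circ f)/\rho$, and its \textbf{defect} is
$$\sigma_f(z;\tau)=\|\tau\|_z^2-\|df_z\tau\|^2_{f(z)}=\partial_\tau\bar\partial_\tau\log Q_f(z).$$
We set
$$\lambda_f(z)=\max_{\tau\neq0}\frac{|\sigma_f(z;\tau)|}{\|\tau\|_z^2},\qquad
\mu_f(z)=\min_{\tau\neq0}\frac{\|df_z\tau\|^2_{f(z)}}{\|\tau\|_z^2}.$$
We call $f$ \textbf{normalized} if $0\in\Omega$, $f(0)=0$ and $df_0\tau=(D\tau,0)$, where $D$ is diagonal with entries $0\leq s_1\leq\cdots\leq s_n$.
\end{definition}

If $\Omega=\B^n$, then $\sigma_f\geq0$ by the Schwarz lemma, and so $\lambda_f=1-\mu_f$. For each $x\in\Omega$ there are automorphisms $\varphi,\psi$ such that $\varphi(0)=x$ and $F=\psi\circ f\circ\varphi$ is normalized. We call $F$ a \textit{renormalization} of $f$ at $x$. The multiplier of an automorphism is the squared modulus of a zero-free holomorphic function. Hence
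\begin{equation}\label{transform}
\lambda_F=\lambda_f\circ\varphi,\qquad \mu_F=\mu_f\circ\varphi,\qquad Q_F=|J|^2\,Q_f\circ\varphi,
\end{equation}
with $J$ holomorphic and zero-free.

Our first proposition says that the defect at one point controls how far the map is from being standard. To deal with local maps, we call $\Omega$ \textit{$\eta$-full} if it contains $\{z\in\B^n:|z-q|>\eta\}$ for some $q\in\partial\B^n$.

\begin{proposition}\label{compact}
For every $r\in(0,1)$ there are $\eta,C>0$ with the following property. Let $f=(f^T,f^\perp):\Omega\to\B^N\subset\C^n\times\C^{N-n}$ be normalized, with $\Omega$ $\eta$-full, and let $\varepsilon=\lambda_f(0)$. Then $\varepsilon=1-s_1^2$, and
$$|f^T(z)-z|\leq C\varepsilon,\qquad |f^\perp(z)|^2\leq C\varepsilon\qquad\text{for }|z|\leq r.$$
\end{proposition}

\begin{proof}
Choose a small $\theta>0$ such that $r_1=1-2\theta$ satisfies $r_1^2>r$, and let $\eta\leq\theta$. Let $f=\sum_{k\geq1}f_k$ be the homogeneous expansion. Call a unit vector $\xi$ \textit{good} if $|\la\xi,q\ra|\leq1-\eta$. The unit disc in $\C\xi$ then lies in $\Omega$, so
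\begin{equation}\label{schwarz}
\sum_{k\geq2}|f_k(\xi)|^2\leq\la(I-D^2)\xi,\xi\ra,\qquad |f(t\xi)|\leq|t|\quad(|t|<1).
\end{equation}
We have $\varepsilon=\|I-D^2\|$. If $\eta$ is small, every unit vector $u$ satisfies $|\la u,\xi\ra|^2>1/2$ for some good $\xi$. So if $\varepsilon>0$, then $-\varepsilon$ is not an eigenvalue of $I-D^2$, by~\eqref{schwarz}. Thus $\varepsilon=1-s_1^2$.

For good $\xi$, \eqref{schwarz} gives $|f^\perp_k(\xi)|^2\leq\varepsilon$. Moreover, the function $1-\la f^T(t\xi),\xi\ra/t$ has nonnegative real part on the unit disc, and its value at $0$ is at most $\|I-D\|\leq\varepsilon$. Carath\'eodory's inequality gives $|\la f_k^T(\xi),\xi\ra|\leq2\varepsilon$ for $k\geq2$.

Now let $\xi\perp u$ be unit vectors with $|\la\xi,q\ra|\leq r_1$. All the vectors $\xi_\phi=\xi\cos\theta+e^{i\phi}u\sin\theta$ are good. The Fourier coefficient of $e^{-i\phi}$ in $\la f_k^T(\xi_\phi),\xi_\phi\ra$ is $\cos^k\theta\sin\theta\,\la f_k^T(\xi),u\ra$. Hence $|f_k^T(\xi)|\leq4\varepsilon/(\cos^k\theta\sin\theta)$ for $k\geq2$. Since $r_1<\cos\theta$, summing over $k$ proves both estimates on $\{|z|=r_1,\ |\la z,q\ra|\leq r_1^2\}$. The maximum principle on the slices $\la z,q\ra=\mathrm{const}$ extends them to $|z|\leq r$.
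\end{proof}

For the rest of this section, $W$ is a linear subspace of $v^\perp\subset\C^n$ and $K=W\cap\B^n$. We write $\pi$ for the orthogonal projection onto $W$, and $z'=z-\pi z$.

An \textit{arc of order $m$ at $x\in K$} is a holomorphic germ $\zeta\mapsto(z(\zeta),t(\zeta))\in\B^n\times\C$, with value $(x,0)$ at $\zeta=0$, such that $(z',t)$ vanishes there to the finite order $m$. We denote by $\dot z'$, $\dot z_1$ and $\dot t$ the coefficients of $\zeta^m$ in $z'$, $z_1$ and $t$. We write $\M[\,\cdot\,]$ for the mean value over the circle of radius $|\zeta|$ about $0$. By Taylor's formula, any smooth function $\gamma$ of $t$ satisfies
\begin{equation}\label{meant}
\M[\gamma(t)]=\gamma(0)+\gamma_{t\bar t}(0)|\dot t|^2|\zeta|^{2m}+o(|\zeta|^{2m}).
\end{equation}

\begin{definition}
Let $R\geq0$ be a smooth function on $\B^n$, with Levi form $L_z(\tau)=\partial_\tau\bar\partial_\tau R(z)$. We call $R$ \textbf{adapted to $W$} if $R=0$ on $K$, the kernel of $L_0$ is $W$, and $z\mapsto L_z(\tau)$ is plurisuperharmonic for every $\tau$.
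\end{definition}

\begin{lemma}\label{adapted}
Let $R$ be adapted to $W$ and $x\in K$. Then $L_x$ is positive semidefinite with kernel $W$. The Levi forms at $x$ of $R/\rho$ and of $\log(1+R/\rho)$ have, relative to $\|\cdot\|_x$, the same eigenvalues as $L_x$ has relative to $|\cdot|$. Along an arc of order $m$ at $x$, we have $R=O(|\zeta|^{2m})$ and
\begin{equation}\label{meanR}
\M[R]=L_x(\dot z')|\zeta|^{2m}+o(|\zeta|^{2m}).
\end{equation}
\end{lemma}

\begin{proof}
All points of $K$ are minima of $R$. So $dR=0$ on $K$, $L_x\geq0$ and $W\subset\ker L_x$. A nonnegative plurisuperharmonic function on $K$ which has a zero vanishes identically. Hence $\ker L_x=\ker L_0$.

Both Levi forms in the statement equal $L_x/\rho(x)$. The spaces $W$ and $W^\perp$ are orthogonal for $\|\cdot\|_x$, and $\|\tau\|_x^2=|\tau|^2/\rho(x)$ on $W^\perp$. This gives the assertion on eigenvalues. Finally, Taylor expansion in $z'$ gives $R=L_x(\dot z')|\zeta|^{2m}+\re(c\zeta^{2m})+o(|\zeta|^{2m})$ for some $c\in\C$.
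\end{proof}

\begin{proposition}\label{isometric}
Let $f:\B^n\to\B^N$ be normalized. If $s_1=1$, then $f$ is standard. If $s_1<1$, then $R=|z|^2-|f|^2$ is adapted to $W=\ker(I-D)$, and for $x\in K$ we have $f(x)=x$ and $\pi\circ df_x=\pi$.
\end{proposition}

\begin{proof}
Here~\eqref{schwarz} holds for all unit vectors. So $R\geq0$, and $f$ is the identity on $\ker(I-D)\cap\B^n$. Since $L_z(\tau)=|\tau|^2-|df_z\tau|^2$, the function $R$ is adapted to $W$ when $s_1<1$. For $x\in K$, any $w\in W$ lies in $\ker L_x$ and satisfies $df_xw=w$. Therefore $\la df_x\tau,w\ra=\la\tau,w\ra$ for all $\tau$.
\end{proof}

In particular, a non-standard map $f:\B^n\to\B^N$ has $\lambda_f>0$ everywhere. The next proposition is the global ingredient of our maximum principles.

\begin{proposition}\label{family}
Let $R$ be adapted to $W$, and let $\Delta$ be a small disc about $0\in\C$. Let $X\subset\B^n\times\Delta$ be an analytic subset which contains the curve $\{(tv,t)\}$ and whose irreducible components all have dimension at least $2$. Let $Z$ be the union of the irreducible components through $0$ of $\{z:(z,0)\in X\}$. Fix $C>0$, and call a point $x\in Z\cap K$ \textbf{controlled} if every arc in $X$ at $x$ satisfies
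\begin{equation}\label{control}
L_x(\dot z')\leq C\rho(x)|\dot t|^2.
\end{equation}

$(i)$ If $0$ is controlled, then $Z\subset K$.

$(ii)$ It is impossible that all $x\in Z$ are controlled and satisfy $L_x(\tau)\geq c|\tau_1|^2$ for all $\tau$, with a fixed $c>0$.
\end{proposition}

\begin{proof}
Since $L_x$ is positive definite on $W^\perp$, every arc in $X$ at a controlled point has $\dot t\neq0$. If $Z\not\subset K$, the curve selection lemma provides an arc in $X$ at $0$ with $t\equiv0$. This proves $(i)$.

Suppose that the situation in $(ii)$ occurs. Let $X'$ be an irreducible component of $X$ containing the given curve. Let $Y$ be the closure in $\B^n\times\Delta\times\mathbb P^1$ of
$$\{(z,t,y):(z,t)\in X',\ t\neq0,\ y=z_1/t\}.$$
Then $Y$ is an irreducible analytic set of dimension at least $2$. It contains $(0,0,1)$, because $y=1$ on the curve. Let $E$ be an irreducible component of $Y\cap\{t=0\}$ through this point, so that $\dim E\geq1$. The projection $E\to\B^n$ is proper. Its image is an irreducible analytic set through $0$, and so lies in $Z$.

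By the curve selection lemma, each $(x,0,y)\in E$ is the center of a holomorphic germ in $Y$ along which $t\not\equiv0$. This germ projects to an arc in $X$ at $x$. Hence $y=\dot z_1/\dot t$, and~\eqref{control} gives
$$|y|^2\leq (C/c)\,\rho(x)\qquad\text{on }E.$$
Thus $y$ is a holomorphic function on $E$ which attains its maximum modulus. So $y\equiv1$, and $\rho(x)\geq c/C$ on $E$. This makes $E$ a compact analytic set of positive dimension in $\B^n\times\{(0,1)\}$, which is absurd.
\end{proof}

\section{Rigidity of holomorphic maps}

We begin with three maximum principles. For the first two, $f:\B^n\to\B^N$ is normalized, $s=s_1<1$ and $\varepsilon=1-s^2$. We use $W$ and $R$ from Proposition~\ref{isometric} and drop the subscript $f$. Thus $Q=1+R/\rho$, and for $x\in K$ the largest eigenvalue of $L_x$ is $\lambda(x)$. For all $z$ and $\tau\neq0$ we have
\begin{equation}\label{ratio}
Q(z)\mu(z)\leq P_{f(z)}(df_z\tau)/P_z(\tau).
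\end{equation}

For small $t$ there is a unique $w(t)\in W$ such that
$$e(t):=df_{tv}(v+w(t))\quad\text{is orthogonal to }W.$$
The vector $e(t)$ is holomorphic on a small disc $\Delta$, and $e(0)=sv$. If $x\in K$, $\tau\neq0$ and $df_x\tau=sv$, then $\pi\tau=0$ by Proposition~\ref{isometric}. In this case~\eqref{ratio} reads
\begin{equation}\label{onK}
\mu(x)\leq s^2/|\tau|^2.
\end{equation}

Call $x\in K$ \textit{extremal} if $df_xv=sv$ and $\mu(x)=s^2$. The origin is extremal. At an extremal point, $v$ is an eigenvector of $L_x$ for its largest eigenvalue $\varepsilon$. Therefore
\begin{equation}\label{eigen}
L_x(\tau)\geq\varepsilon|\tau_1|^2,\qquad \la df_xv,df_x\tau\ra=s^2\bar\tau_1.
\end{equation}

\begin{lemma}\label{expansion}
Let $(z,t)$ be an arc of order $m$ at an extremal point $x$. Suppose that $df_z\tau=b\,e(t)$ along the arc, where $\tau$ and $b$ are holomorphic in $\zeta$, $\tau(0)=v$ and $\tau_1\equiv1$. Then
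\begin{equation}\label{kappa}
Q(z)\mu(z)\leq|b|^2\big(|e(t)|^2+\kappa\big),\quad\text{where }\kappa=O(|\zeta|^{2m})\text{ and }\M[\kappa]\leq o(|\zeta|^{2m}).
\end{equation}
\end{lemma}

\begin{proof}
We have $f(z)=\pi z+df_xz'+o(|\zeta|^m)$ and $e(t)\perp W$. So~\eqref{eigen} gives $\la e(t),f(z)\ra=s^2\bar z_1+o(|\zeta|^m)$. Next, $\pi\,df_z\tau=0$ and $\pi\circ df_z=\pi+O(|z'|)$, so the holomorphic function $\pi\tau$ is $O(|\zeta|^m)$. Hence
$$\la\tau,z\ra=\la\tau',z'\ra+\la\pi\tau,\pi z\ra=\overline{\dot z_1\zeta^m}+c\zeta^m+o(|\zeta|^m)$$
for some $c\in\C$. Since $|\tau|\geq1$, the inequality~\eqref{ratio} gives the bound in~\eqref{kappa} with
$$\kappa=\frac{s^4|z_1|^2-s^2|\la\tau,z\ra|^2}{\rho(x)}+o(|\zeta|^{2m}).$$
The mean of the numerator is $\big((s^4-s^2)|\dot z_1|^2-s^2|c|^2\big)|\zeta|^{2m}+o(|\zeta|^{2m})$.
\end{proof}

\begin{proposition}\label{max1}
If $N\leq2n-1$ and $0<s<1$, then $\mu\geq s^2$ cannot hold on all of $\B^n$.
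\end{proposition}

\begin{proof}
Suppose that it does. Then $f$ is an immersion, and
$$X=\{(z,t)\in\B^n\times\Delta:\ e(t)\in df_z(\C^n)\}$$
is locally given by $N-n\leq n-1$ equations. It contains $\{(tv,t)\}$, so Proposition~\ref{family} applies. The solution $\xi$ of $df_z\xi=e(t)$ is holomorphic on $X$.

Take an arc in $X$ at an extremal point $x\in Z$. Lemma~\ref{expansion}, with $\tau=\xi/\xi_1$ and $b=1/\xi_1$, gives
$$\log s^2\leq\log\mu\leq\log|b|^2+\log|e(t)|^2+\frac{\kappa}{s^2}-\frac{R}{\rho(x)}+o(|\zeta|^{2m}).$$
The function $\log|b|^2$ is harmonic and vanishes at $\zeta=0$. Taking means and using~\eqref{meant} and~\eqref{meanR}, we obtain~\eqref{control} with a constant that depends only on the function $e$. So the extremal points of $Z$ are controlled. In particular $Z\subset K$.

By~\eqref{onK}, we now have $|\xi|\leq1$ on $Z\times\{0\}$, while $\xi(0,0)=v$. The maximum principle gives $\xi\equiv v$ there. Hence all points of $Z$ are extremal. In view of~\eqref{eigen}, this contradicts Proposition~\ref{family}$(ii)$.
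\end{proof}

At the cost of one dimension, we can allow an arbitrary holomorphic weight, and $f$ need not be an immersion.

\begin{proposition}\label{max2}
If $N\leq2n-2$ and $0\leq s<1$, there is no holomorphic function $a$ on $\B^n$ such that $|a(0)|=1$ and $|a|^2Q\lambda\leq\varepsilon$ on $\B^n$.
\end{proposition}

\begin{proof}
Suppose that $a$ exists. Let $X$ be the set of $(z,t)\in\B^n\times\Delta$ for which the linear map $\tau\mapsto df_z\tau-\tau_1e(t)$ is not injective. This is the degeneracy locus of a holomorphic $N\times n$ matrix, so its components have codimension at most $N-n+1\leq n-1$. It contains $\{(tv,t)\}$, so Proposition~\ref{family} applies.

We first note that $x\in Z\cap K$ is controlled, with a constant depending only on $e$, provided that $|a(x)|=1$ and~\eqref{kappa} holds with $b=1$ for all arcs in $X$ at $x$. Indeed, $Q\lambda=Q-Q\mu\geq1+R/\rho-|e(t)|^2-\kappa$ along such an arc. Therefore
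$$\log\varepsilon\geq\log|a|^2+\log(1-|e(t)|^2)+\frac1\varepsilon\Big(\frac R{\rho(x)}-\kappa\Big)+o(|\zeta|^{2m}),$$
and we take means as before.

\textit{Case 1: $s>0$.} Near an extremal point $df_z$ is injective. So on $X$ there is a unique solution of $df_z\tau=e(t)$. It is holomorphic and has $\tau_1=1$. By Lemma~\ref{expansion}, every extremal $x\in Z$ with $|a(x)|=1$ is controlled. In particular $Z\subset K$.

For $x\in Z$ near $0$, \eqref{onK} gives $\lambda(x)\geq1-s^2/|\tau|^2\geq\varepsilon$, and so $|a(x)|\leq1$. By the maximum principle, $a$ is constant on $Z$ near $0$. This forces $|\tau|=1$, that is, $\tau=v$. The identities $a(x)=a(0)$ and $df_xv=sv$ extend to all of $Z$, because every component of $Z$ passes through $0$. The first gives $\lambda\leq\varepsilon$ on $Z$, and the second gives $\lambda\geq\varepsilon$. So all points of $Z$ are extremal and controlled. With~\eqref{eigen}, this contradicts Proposition~\ref{family}$(ii)$.

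\textit{Case 2: $s=0$.} Among all counterexamples $(f,a)$ with $s=0$, we take one for which $\dim W$ is maximal. At each point of $X$ there is a unit vector $\tau$ with $df_z\tau=\tau_1e(t)$. Along an arc at a point of $K$ we have $\la e(t),f(z)\ra=\la e(t),f(z)-\pi z\ra=O(|\zeta|^{2m})$, since $e(0)=0$. Hence~\eqref{ratio} gives
$$Q\mu\leq P_{f(z)}(e(t))=|e(t)|^2+o(|\zeta|^{2m}).$$
So every $x\in Z\cap K$ with $|a(x)|=1$ is controlled, and $Z\subset K$. On $Z$ the differential of $f$ is not injective, so $Q=\lambda=1$ and $|a|\leq1$ there. By the maximum principle $|a|=1$ on $Z$, and all points of $Z$ are controlled.

By Proposition~\ref{family}$(ii)$, there must be points $x_j\in Z$ for which the smallest eigenvalue of $L_{x_j}$ on $W^\perp$ tends to $0$. Let $f_j$ be a renormalization of $f$ at $x_j$. By~\eqref{transform}, there are holomorphic functions $a_j$ with $|a_j(0)|=1$ and $|a_j|^2Q_{f_j}\lambda_{f_j}\leq1$. A subsequence of the $f_j$ converges to a normalized map $F$ with $s_1=0$. Since $\lambda_F>0$ everywhere, the $a_j$ are locally bounded along this subsequence. So $F$ is again a counterexample. By Lemma~\ref{adapted}, the kernel of $\sigma_F(0;\cdot)$ has dimension greater than $\dim W$. This contradicts our choice of $f$.
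\end{proof}

When the defect tends to zero under rescaling, we will need a linearized form of the last proposition.

\begin{proposition}\label{max3}
Let $N\leq2n-2$. Let $h:\B^n\to\C^n$ and $g:\B^n\to\C^{N-n}$ be holomorphic maps vanishing at $0$, with $dg_0=0$ and $dh_0=-\Lambda/2$, where $\Lambda$ is real diagonal and $\Lambda v=v$. Suppose that $R:=-2\re\la h,z\ra-|g|^2\geq0$, and put
$$T(z,\tau)=\frac{\partial_\tau\bar\partial_\tau(R/\rho)(z)}{\|\tau\|_z^2},\qquad \ell(z)=\max_{\tau\neq0}T(z,\tau).$$
Then there is no holomorphic function $a$ on $\{\ell>0\}$ with $|a(0)|=1$ and $|a|^2\ell\leq1$.
\end{proposition}

\begin{proof}
Let $W=\ker\Lambda$. For $w\in K$, the mean of $R(e^{i\phi}w)$ over $\phi$ equals that of $-|g(e^{i\phi}w)|^2$. Since $R\geq0$, it follows that $R=0$ on $K$. Also $L_z(\tau)=-2\re\la dh_z\tau,\tau\ra-|dg_z\tau|^2$. Hence $R$ is adapted to $W$.

Suppose that $a$ exists. Write $\partial_1=\partial/\partial z_1$, and define $X\subset\B^n\times\Delta$ by the $N-n+1\leq n-1$ equations
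$$\partial_1h_1(z)=\partial_1h_1(tv),\qquad \partial_1g(z)=\partial_1g(tv).$$
Proposition~\ref{family} applies to $X$. On $X$ we have $L_z(v)=\gamma(t)$, where $\gamma(t)=L_{tv}(v)$ and $\gamma(0)=1$. For $x\in Z\cap K$, Lemma~\ref{adapted} then gives $\ell(x)\geq1$. So $a$ is defined near $x$ and $|a(x)|\leq1$.

Assume that $|a(x)|=1$. Then $v$ is an eigenvector of $L_x$ for its largest eigenvalue $1$. It follows that $L_x(\tau)\geq|\tau_1|^2$. It also follows that $\partial_1R=\bar z_1+c\zeta^m+o(|\zeta|^m)$ along any arc of order $m$ at $x$, for some $c\in\C$. If the arc lies in $X$, direct differentiation gives
\begin{align*}
T(z,v)&=\frac{L_z(v)+\big(R+2\re(z_1\partial_1R)\big)/\rho+2R|z_1|^2/\rho^2}{1+|z_1|^2/\rho}\\
&=\gamma(t)+\frac{R+|z_1|^2+2\re(c\dot z_1\zeta^{2m})}{\rho(x)}+o(|\zeta|^{2m}).
\end{align*}
Taking means in $\log|a|^2+\log T(z,v)\leq0$, we obtain~\eqref{control} with a constant depending only on $\gamma$. So $x$ is controlled.

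In particular $0$ is controlled, and $Z\subset K$. The maximum principle gives $|a|=1$ on $Z$. This contradicts Proposition~\ref{family}$(ii)$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{growth}
There is $\delta=\delta(n)\in(0,1)$ with the following property. Let $N\leq2n-2$, and let $U$ be a Euclidean ball centered at $p\in\partial\B^n$. Then every holomorphic map $f:U\cap\B^n\to\B^N$ satisfying $1-|f(z)|\leq C(1-|z|)^{1-\delta}$ for some $C$ is standard.
\end{theorem}

\begin{proof}
First consider one non-standard map $f$ satisfying the estimate with some $\delta\in(0,1)$. The involution $\varphi_x$ of $\B^n$ exchanging $0$ and $x$ satisfies $1-\la\varphi_x(z),x\ra=\rho(x)/(1-\la z,x\ra)$. So, given a neighborhood $V$ of $p$ and $\eta>0$, the renormalizations of $f|_{V\cap\B^n}$ at all points close enough to $p$ have $\eta$-full domains. By Proposition~\ref{compact}, there is therefore a smaller ball $V\Subset U$ centered at $p$ such that $0<\lambda_f\leq1$ on $\overline V\cap\B^n$. (A zero of $\lambda_f$ would make $f$ standard.)

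Since $Q_f\leq2C\rho^{-\delta}$, for each $A>0$ the positive function
$$\Phi=|e^{A\la z,p\ra}|^2\,Q_f\,\lambda_f\,\rho^{2\delta}$$
tends to $0$ at the sphere. So it attains its maximum over $\overline V\cap\B^n$ at some point $x$. As $A\to\infty$ we have $x\to p$, because $\re\la z,p\ra$ peaks at $p$. Let $F=\psi\circ f\circ\varphi$ be a renormalization of $f|_{V\cap\B^n}$ at $x$. By~\eqref{transform}, and since $\log Q_\varphi$ is pluriharmonic on $\B^n$, we have
$$\frac{\Phi\circ\varphi}{\Phi(x)}=\frac{|a|^2Q_F\lambda_F\,\rho^{2\delta}}{\lambda_F(0)}$$
for a holomorphic function $a$ with $|a(0)|=1$.

Now suppose that no $\delta$ has the required property. For some fixed $N$, the construction above gives numbers $\delta_j,\eta_j\to0$, normalized maps $f_j$ on $\eta_j$-full domains $\Omega_j$, and holomorphic functions $a_j$, such that
\begin{equation}\label{weighted}
|a_j(0)|=1,\qquad |a_j|^2Q_{f_j}\lambda_{f_j}\,\rho^{2\delta_j}\leq\varepsilon_j:=\lambda_{f_j}(0)\quad\text{on }\Omega_j.
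\end{equation}
Here $0<\varepsilon_j\leq1$. We pass to subsequences freely, and assume that $\varepsilon_j\to\varepsilon$.

Suppose $\varepsilon>0$. The $f_j$ converge to a normalized map $F:\B^n\to\B^N$ with $\lambda_F(0)=\varepsilon$. Since $\lambda_F>0$ everywhere, \eqref{weighted} shows that the $a_j$ are locally bounded. Their limit contradicts Proposition~\ref{max2}.

Suppose $\varepsilon=0$, and write $f_j=(z+\varepsilon_jh_j,\sqrt{\varepsilon_j}\,g_j)$. By Proposition~\ref{compact}, $h_j\to h$ and $g_j\to g$ locally uniformly on $\B^n$. Since $\varepsilon_j=1-s_1(f_j)^2$, the first jets of $h$ and $g$ at $0$ are as in Proposition~\ref{max3}. We have $Q_{f_j}=1+\varepsilon_jR_j/\rho$, where
$$R_j=-2\re\la h_j,z\ra-\varepsilon_j|h_j|^2-|g_j|^2\longrightarrow R=-2\re\la h,z\ra-|g|^2.$$
We may assume that the boundary points in the definition of fullness converge to a point $q$. If $z\notin\C q$, then $R_j(z)\geq0$ for large $j$ by~\eqref{schwarz}. Hence $R\geq0$ on $\B^n$.

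Finally, $\varepsilon_j^{-1}\log Q_{f_j}\to R/\rho$ locally uniformly with all derivatives. So $\varepsilon_j^{-1}\sigma_{f_j}(z;\tau)/\|\tau\|_z^2\to T(z,\tau)$. By~\eqref{weighted}, the $a_j$ are locally bounded on $\{\ell>0\}$, and their limit satisfies $|a|^2\ell\leq1$. This contradicts Proposition~\ref{max3}.
\end{proof}

\begin{theorem}\label{immersion}
Let $N\leq2n-1$. Every holomorphic map $f:\B^n\to\B^N$ with $\inf\mu_f>0$ is standard.
\end{theorem}

\begin{proof}
Write $\inf\mu_f=s^2$ with $s>0$. The renormalizations of $f$ along a minimizing sequence subconverge to a normalized map $F$ with $\mu_F\geq\mu_F(0)=s^2$. Proposition~\ref{max1} forces $s=1$. So $f$ is standard by Proposition~\ref{isometric}.
\end{proof}

The hypothesis on the differential can be replaced by a coarse one, which holds for all quasi-isometric embeddings.

\begin{theorem}\label{coarse}
Let $N\leq2n-1$ and let $f:\B^n\to\B^N$ be holomorphic. Suppose that the preimages of the hyperbolic balls of some fixed positive radius have uniformly bounded hyperbolic diameter. Then $f$ is standard.
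\end{theorem}

\begin{proof}
We use the invariant pseudohyperbolic distance $[z,w]=|\varphi_z(w)|$. It satisfies $[z,z+e]=\rho(z)\|e\|_z/|\rho(z)-\la e,z\ra|$, and so
\begin{equation}\label{distance}
\frac{\|e\|_z}{1+\|e\|_z}\leq[z,z+e]\leq\frac{\|e\|_z}{1-\|e\|_z},\qquad
\frac{|e|}{\sqrt{\rho(z)}}\leq\|e\|_z\leq\frac{|e|}{\rho(z)}.
\end{equation}
The second inequality is for $\|e\|_z<1$. The last one is strict unless $e$ and $z$ are linearly dependent. By hypothesis there are $b_0,b_1\in(0,1)$ such that $[f(z),f(w)]\leq b_0$ implies $[z,w]\leq b_1$. The same holds for every renormalization $F$ of $f$.

Let $y\in\B^n$ and $0<r<1$, and suppose that $|F(y)|\leq b_0(1-r^2)/2$. The analytic set $\{(z,w):F(w)-F(z)=F(y)\}$ contains $(0,y)$. It has no isolated points, since $N<2n$. On its part where $|z|\leq r$ we have $|F(z)|\leq r$, hence $[F(z),F(w)]\leq b_0$ and $[z,w]\leq b_1$. So this part is compact. The maximum principle for $|w-z|$ yields $z,w$ with
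\begin{equation}\label{secant}
|z|=r,\qquad F(w)-F(z)=F(y),\qquad |w-z|\geq|y|.
\end{equation}
As $[z,w]\leq b_1$, \eqref{distance} gives $|y|^2\leq C(1-r^2)$, with $C$ depending only on $b_1$. Optimizing in $r$, we get $|F(y)|\geq c_0|y|^2$ for a uniform $c_0>0$. (This is trivial if $|F(y)|\geq b_0/2$.) In invariant form,
\begin{equation}\label{quadratic}
[f(z),f(w)]\geq c_0[z,w]^2\qquad\text{for all }z,w\in\B^n.
\end{equation}

Let $c\in[c_0,\infty]$ be the lower limit of $[f(z),f(w)]/[z,w]^2$ over pairs with $0<[z,w]\to0$. We claim that $c=\infty$. Otherwise there are renormalizations $F_j\to F$ and points $y_j\to0$ such that $e_j=F_j(y_j)$ satisfies $|e_j|/|y_j|^2\to c$ and $e_j/|e_j|\to u$. Choose $z_j,w_j$ as in~\eqref{secant} with $r=1/2$, and assume that $z_j\to z$. By~\eqref{distance},
$$[F_j(z_j),F_j(w_j)]=\big(c\|u\|_{F(z)}+o(1)\big)|y_j|^2,\qquad [z_j,w_j]^2\geq\frac{1-o(1)}{\rho(z)}|y_j|^2.$$
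Also $[z_j,w_j]\to0$ by~\eqref{quadratic}. The definition of $c$ now gives $\|u\|_{F(z)}\geq1/\rho(z)$. On the other hand, $\|u\|_{F(z)}\leq1/\rho(F(z))\leq1/\rho(z)$. Hence $|F(z)|=|z|$ and $F(z)\in\C u$. By the equality case of the Schwarz lemma, $dF_0\xi=u$ for some unit vector $\xi$. But then
$$F_j(|e_j|\xi)-F_j(y_j)=o(|y_j|^2),\qquad \big||e_j|\xi-y_j\big|=(1+o(1))|y_j|,$$
contrary to~\eqref{quadratic}. This proves the claim.

Consequently there is $r\in(0,1/2]$ such that $|F(y)|\geq3r^2$ for all renormalizations $F$ and all $|y|=r$. Since $|F(y)-dF_0y|\leq2r^2$, we get $|dF_0y|\geq r|y|$. So $\mu_f\geq r^2$, and Theorem~\ref{immersion} applies.
\end{proof}

\section{Proper maps between balls}\label{proper}

We now pass from the growth of the multiplier to boundary regularity. Let $\delta$ be as in Theorem~\ref{growth}.

\begin{theorem}\label{holder}
Let $N\leq2n-2$ and $\alpha=(1-\delta)/2$. Let $U$ be a Euclidean ball centered at $p\in\partial\B^n$. Suppose that $f:U\cap\B^n\to\B^N$ is holomorphic and extends continuously to $U\cap\overline{\B^n}$. If the boundary values lie in $\partial\B^N$ and are $\alpha$-H\"older continuous, then $f$ is standard.

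In particular, every nonconstant CR map of class $C^\alpha$ from a connected open subset of $\partial\B^n$ to $\partial\B^N$ is the restriction of a standard map.
\end{theorem}

\begin{proof}[Proof and remarks.]
Fix a small $\eta>0$ and let $G=\{t\in\C:|t|<1,\ |1-t|<\eta\}$. For $\xi\in\partial\B^n$ near $p$, the function
$$u(t)=1-\re\la f(t\xi),f(\xi)\ra$$
is harmonic on $G$, continuous on $\overline G$, and at most $2$. For $|t|=1$ it equals $\frac12|f(t\xi)-f(\xi)|^2$. So $u\leq C|1-t|^{2\alpha}$ on $\partial G$, uniformly in $\xi$. The harmonic function $\re\big((1-t)^{2\alpha}\big)$ is at least $\cos(\pi\alpha)|1-t|^{2\alpha}$ on $\overline G$, and $\cos(\pi\alpha)>0$. By the maximum principle,
$$1-|f(t\xi)|\leq u(t)\leq C'(1-t)^{1-\delta}\qquad(1-\eta<t<1).$$
So Theorem~\ref{growth} applies near $p$.

By Lewy's extension theorem, a continuous CR map extends holomorphically to the inner side of the sphere, continuously up to the boundary. If it is nonconstant with values in $\partial\B^N$, the maximum principle shows that near the sphere the extension takes values in $\B^N$. This gives the second assertion.

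For proper maps of class $C^2$ up to the boundary, the theorem is due to Huang~\cite{Hu}. For maps holomorphic across the boundary it is due to Faran~\cite{Fa}, and another proof is given in~\cite{GN}. Neither result is used here.
\end{proof}

\begin{theorem}
Let $N\leq2n-1$, let $\Gamma\subset\mathrm{Aut}(\B^n)$ be a cocompact lattice, and let $f:\B^n\to\B^N$ be holomorphic and equivariant under a homomorphism $\chi:\Gamma\to\mathrm{Aut}(\B^N)$. If $f$ is an immersion, or if $\chi$ has finite kernel and discrete image, then $f$ is standard.
\end{theorem}

\begin{proof}[Proof and remarks.]
In the first case $\mu_f$ is positive and $\Gamma$-invariant, so Theorem~\ref{immersion} applies. In the second case $\Gamma$ acts cocompactly on $\B^n$ and properly on $\B^N$, so Theorem~\ref{coarse} applies.

Immersions between compact ball quotients were treated by Cao--Mok~\cite{CM} by means of Chern classes. Convex cocompact representations were treated by Yue~\cite{Yu}.
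\end{proof}

It remains to prove Theorem~\ref{intro2}. We follow the scheme of L\o w~\cite{Lo}, Forstneri\v c~\cite{Fo1}, Dor~\cite{Do} and Hakim~\cite{Ha}, in which one repeatedly adds peak functions in directions orthogonal to the current map. H\"older continuous examples in large codimension are due to Stens\o nes~\cite{St}. To reach codimension one we need a lower bound which is uniform in the scale. We obtain it from the Lov\'asz local lemma~\cite{AS}: if each of finitely many events has probability at most $P$ and is mutually independent of all but $k$ of the others, and if $3P(k+1)\leq1$, then with positive probability none of them occurs.

Below, $C$ denotes constants depending only on $n$. On $S=\partial\B^n$ we use the metric $d(z,w)=|1-\la z,w\ra|^{1/2}$. Its balls of radius $r\leq1$ have measure comparable to $r^{2n}$ (see~\cite[Section 5.1]{Ru}). For $0<r\leq1/2$, fix a maximal $r$-separated set $\mathcal P_r\subset S$. For $p\in\mathcal P_r$ and $q\in S$, put
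$$k_p(z)=\Big(1+\frac{1-\la z,p\ra}{r^2}\Big)^{-2n-1},\qquad m_p(q)=\Big(1+\frac{d(p,q)}r\Big)^{-4n-2}.$$
For $A\geq1$, a ball of radius $Ar$ contains at most $CA^{2n}$ points of $\mathcal P_r$. Hence
\begin{equation}\label{sums}
\sum_pm_p(q)\Big(1+\frac{d(p,q)}r\Big)\leq C,\qquad \sum_{d(p,q)\geq Ar}m_p(q)\leq CA^{-2n-2}.
\end{equation}

On $S_q=\{z\in S:d(z,q)\leq r\}$ we use the rescaled coordinates
$$y_0=\frac{1-\la z,q\ra}{r^2},\qquad y=\frac{z-\la z,q\ra q}{r}.$$
They satisfy $|(y_0,y)|\leq2d(z,q)/r$, and they identify $S_q$ with the piece of real hypersurface $\{2\re y_0=r^2|y_0|^2+|y|^2,\ |y_0|\leq1\}$. The function $(1-\la z,p\ra)/r^2$ has nonnegative real part. It is affine in $(y_0,y)$, with gradient at most $C(1+d(p,q)/r)$. It follows that
\begin{equation}\label{peak}
k_p|_{S_q}\ \text{is bounded by }Cm_p(q)\text{ and is }Cm_p(q)\text{-Lipschitz in }(y_0,y).
\end{equation}

\begin{lemma}\label{nonvanishing}
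There is $c=c(n)>0$ with the following property. For any $r\leq1/2$ and any $n$-dimensional subspaces $V_p\subset\C^{n+1}$, $p\in\mathcal P_r$, there are vectors $a_p\in V_p$ with $|a_p|\leq1$ such that $|\sum_pa_pk_p|\geq c$ on $S$.
\end{lemma}

\begin{proof}
Choose the $a_p$ independently and uniformly in the unit balls of the $V_p$. Let $A$ be large and $\eta=A^{-2n-1}$. For $q\in\mathcal P_r$, let $G_q=\sum_{d(p,q)<Ar}a_pk_p$, and let $\mathcal E_q$ be the event that $|G_q|\leq\eta$ somewhere on $S_q$.

In the rescaled coordinates, $G_q$ is $C$-Lipschitz and $S_q$ has an $\eta$-net of at most $C\eta^{1-2n}$ points. We have $|k_q|\geq2^{-2n-1}$ on $S_q$. By conditioning on the $a_p$ with $p\neq q$, we see that at each point of the net the inequality $|G_q|\leq C\eta$ has probability $O(\eta^{2n})$. So $\mathcal E_q$ has probability at most $C\eta$.

The event $\mathcal E_q$ is mutually independent of the $\mathcal E_{q'}$ with $d(q,q')>2Ar$, and there are at most $CA^{2n}$ other events. For large $A$, the local lemma gives a choice of the $a_p$ for which no $\mathcal E_q$ occurs. By~\eqref{sums}, the terms omitted from $G_q$ contribute at most $CA^{-2n-2}\leq\eta/2$ on $S_q$. Since the sets $S_q$, $q\in\mathcal P_r$, cover $S$, we can take $c=\eta/2$.
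\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro2}]
We fix a small $\beta>0$, then put $\gamma=\min\{\beta^2c^2/8,1/16\}$, and then fix a large $B$. All three depend only on $n$. Let $r_0\leq1/2$, $r_j=r_0B^{-j}$ and $E_j=(1-\gamma)^j$. We write $\mathrm{Lip}$ for the Lipschitz constant on $(S,d)$. We will construct maps $f_j$ into $\C^{n+1}$, holomorphic near $\overline{\B^n}$, such that $u_j=1-|f_j|^2$ satisfies
\begin{equation}\label{induction}
E_j/2\leq u_j\leq E_j\ \text{ on }S,\qquad \mathrm{Lip}(f_j)\leq\sqrt{E_j}/r_j,\qquad \mathrm{Lip}(u_j)\leq E_j/r_j.
\end{equation}

Start with $f_0=0$. Given $f_j$, write $E=E_j$ and $r=r_{j+1}$. Apply Lemma~\ref{nonvanishing} with subspaces $V_p$ orthogonal to $f_j(p)$, and set
$$f_{j+1}=f_j+g,\qquad g=\beta\sqrt E\sum_{p\in\mathcal P_r,\ u_j(p)\geq3E/4}a_pk_p.$$
We have $|\la a_p,f_j(z)\ra|\leq|f_j(z)-f_j(p)|\leq\sqrt E\,d(z,p)/(Br)$. So~\eqref{sums} and~\eqref{peak} give, on $S$,
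$$|g|+r\,\mathrm{Lip}(g)\leq C\beta\sqrt E,\qquad |\la g,f_j\ra|+r\,\mathrm{Lip}\la g,f_j\ra\leq CE/B.$$
Since $u_{j+1}=u_j-|g|^2-2\re\la g,f_j\ra$, the two Lipschitz bounds in~\eqref{induction} hold for $j+1$. We also have $|g|^2\leq E/8$.

To check the first condition in~\eqref{induction}, note that $|u_j(p)-u_j(z)|<E/8$ whenever $d(z,p)<Br/8$. If $u_j(z)\geq7E/8$, then all these $p$ occur in the sum. So $|g(z)|^2\geq\beta^2c^2E/4\geq2\gamma E$ by Lemma~\ref{nonvanishing} and~\eqref{sums}. If $u_j(z)\leq5E/8$, then none of them occurs, and $|g(z)|^2\leq CE/B$. It follows that at every point of $S$,
$$E/2-CE/B\leq u_{j+1}\leq(1-2\gamma)E+CE/B.$$
Since $B$ is large, this completes the induction.

By the maximum principle, the $f_j$ converge uniformly on $\overline{\B^n}$ to a map $f$, and $|f-f_j|\leq C\sqrt{E_j}$. On $S$ we have $|f|=1$, and $|f(z)-f(w)|\leq C\sqrt{E_j}$ whenever $d(z,w)\leq r_j$. As $E_j$ and $r_j$ are geometric sequences and $d(z,w)^2\leq|z-w|$, the boundary values of $f$ are H\"older continuous.

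Finally, $|f_{j+1}-f_j|\leq Cr_{j+1}^{2n+2}$ on $\{|z|\leq1/2\}$. If $r_0$ is small, then $|f|\leq1/10$ there. So $f$ is nonconstant, and it maps $\B^n$ properly into $\B^{n+1}$. It is not an isometry, and hence not standard.
\end{proof}

\end{document}
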